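\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\ical}{\mathcal{I}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\fg}{\mathrm{fg}}
\newcommand{\fp}{\mathrm{fp}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
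\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}

\title{Rational Equivariant Spectra for Compact Hausdorff Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We construct a symmetric monoidal algebraic model for rational $G$-spectra, for every compact Hausdorff group $G$. When $G$ has finite rank, the model consists of the differential objects of an explicit abelian category. For a compact Lie group this category has injective dimension equal to the rank of $G$, which proves a conjecture of Greenlees.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a compact Hausdorff group. Rational $G$-spectra represent the $G$-equivariant cohomology theories with values in rational vector spaces, and one would like to replace them by algebra. There are two things to ask for. The first is an abelian category $\acal(G)$, built from the subgroups of $G$, whose differential objects have the homotopy theory of rational $G$-spectra. The second is the injective dimension of $\acal(G)$, which controls the length of the resulting Adams spectral sequence.

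Barnes \cite{Bar11} supplied both for the $p$-adic integers, and proposed general compact Hausdorff groups as a further goal. His Quillen equivalence was extended to all profinite groups by Barnes and Sugrue \cite{BS}, and made symmetric monoidal by Balchin, Barnes and Barthel \cite{BBB}.

For compact Lie groups, Greenlees \cite{Gre06} conjectured that such an $\acal(G)$ exists and has injective dimension $\rank G$. Models are known for finite groups \cite{GM95,SS03}, for $SO(2)$, $O(2)$ and $SO(3)$ \cite{Gre99,Bar17,Ked}, for tori \cite{GS18}, and for free and toral spectra \cite{GS14,BGK}. Most recently Greenlees has treated the subgroups of $SU(3)$ and $Sp(2)$, see \cite{Gre26}, where a programme for the general case is also announced. For arbitrary compact Lie groups, Balchin, Barthel and Greenlees \cite{BBG} showed that rational $G$-spectra are assembled from algebraic pieces, leaving open whether the assembly is algebraic.

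Now we describe our model, which is definition \ref{def:model}. Let $V$ be a complex representation of $G$ containing the complexified adjoint representation of $G/\ker V$. To a chain $\sigma=(H_0\supsetneq\dots\supsetneq H_n)$ of isotropy groups of sums of copies of $V$ we attach a compact Lie group and a graded ring
$$
W_\sigma=\Big(\bigcap_i N_GH_i\Big)/H_n,\qquad
R_\sigma=H^*(BW_\sigma^e;\qq)\big[e(V^{H_n}/V^{H_0})^{-1}\big].
$$
Here $W^e$ is the identity component of $W$ and $e(-)$ is the Euler class. An object of the abelian category $\acal_V$ is a collection of graded $R_\sigma$-modules $M_\sigma$, equivariant for conjugation, with compatible isomorphisms $R_\tau\otimes_{R_\sigma}M_\sigma\cong M_\tau$ for $\sigma\subseteq\tau$. Up to conjugacy there are only finitely many chains. Enlarging $V$ gives exact functors, and $\acal(G)$ is the colimit of the categories $\acal_V$.

We write $D(-)$ for the derived $\infty$-category of differential objects. The \textbf{rank} of $G$ is the supremum of the ranks of its Lie quotients.

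\begin{theorem}\label{thm:main}
Let $G$ be a compact Hausdorff group.
\begin{enumerate}
\item There is a symmetric monoidal equivalence $\Sp_{G,\qq}\simeq\colim_V D(\acal_V)$, where the algebraic side carries the derived tensor product over the rings $R_\sigma$.
\item If $G$ has finite rank, then this colimit is $D(\acal(G))$, and rational $G$-spectra are Quillen equivalent to the differential objects of $\acal(G)$.
\item Suppose that $G$ is second countable and has finite rank $r$. The injective dimension of $\acal(G)$ is $r$ if $G$ is a Lie group, and $r+1$ otherwise.
\end{enumerate}
\end{theorem}

In particular, the conjecture of Greenlees holds for all compact Lie groups. The Adams short exact sequence of \cite{Bar11} holds for all second countable profinite groups. The hypothesis of finite rank in part 2 cannot be dropped: for an infinite product of circles there is a non-zero rational $G$-spectrum whose homology in $\acal(G)$ is zero.

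Several ingredients come from earlier work. Diagrams of polynomial rings with Euler classes inverted, and injectives coinduced from torsion modules at one subgroup, are taken from the torus case \cite{Gre08,GS18}. The description of a single stratum is that of \cite{GS14}, and passing to a colimit of simpler categories is the method of \cite{BBB}. The new step is to approximate by the isotropy of one representation. This replaces the space of subgroups by a finite poset, and the adjoint representation makes the resulting diagram of rings flat. We then prove that the whole diagram is formal, by a rational version of the Chern--Weil construction. We do not attempt a general comparison of $\acal(G)$ with the abelian categories used previously for particular Lie groups.

\subsection*{Organisation}

Section \ref{sec:spectra} writes rational $G$-spectra as a colimit of categories $\Sp_V$. Section \ref{sec:flags} studies chains of subgroups and their rings. We define the algebraic model and find its injectives in section \ref{sec:model}, and prove formality in section \ref{sec:formal}. Parts 1 and 2 of theorem \ref{thm:main} are proved in section \ref{sec:proof}, and part 3 in section \ref{sec:adams}. Section \ref{sec:relations} discusses profinite groups, the circle and the infinite torus.

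\section{Rational $G$-spectra}\label{sec:spectra}

Subgroups are closed, cohomology has rational coefficients and $W_GH=N_GH/H$. Fix a complete complex $G$-universe. A finite dimensional subrepresentation $V$ is \textbf{admissible} if it contains a copy of $\Lie(G/\ker V)\otimes\cc$. Adding this summand does not change the kernel, so the admissible representations form a cofinal directed set. From now on $V$ and $V'$ are admissible. All constructions that involve only $V$ take place in the compact Lie group $G/\ker V$.

For a subgroup $H$, let $c_V(H)$ be the pointwise stabiliser of $V^H$, so that $V^{c_V(H)}=V^H$. Let $\lcal_V$ be the set of subgroups $H$ with $c_V(H)=H$. We will often use that
\begin{equation}\label{eq:galois}
\text{if } J\in\lcal_V \text{ and } V^J\subseteq V^H, \text{ then } H\subseteq J.
\end{equation}
The members of $\lcal_V$ are the isotropy groups of $V^{\oplus n}$, for any $n\geqslant\dim V$. So $\lcal_V$ contains $G$ and $\ker V$, is closed under conjugation and intersection, and has finitely many conjugacy classes. If $V\subseteq V'$, then $\lcal_V\subseteq\lcal_{V'}$ and $c_Vc_{V'}=c_V$. By the Mostow--Palais embedding theorem, the union of the $\lcal_V$ is the set of subgroups that contain the kernel of some representation.

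Let $\scal_V$ be the $\infty$-category of finite $G$-CW complexes with isotropy in $\lcal_V$. It has finite products, by equivariant triangulation of the manifolds $G/H\times G/K$.

\begin{definition}
Let $\Sp_V$ be the presentably symmetric monoidal $\infty$-category obtained from $\Ind(\scal_V)$ by passing to pointed objects, inverting $S^1$ and $S^V$, and rationalising. Let $\Sp_{G,\qq}$ be obtained in the same way from $\Ind(\bigcup_V\scal_V)$ by inverting all representation spheres.
\end{definition}

Here inversion is the universal construction of \cite[Section 2]{Rob}. By its universal property, $\Sp_{G,\qq}=\colim_V\Sp_V$. Colimits of this kind are always taken among presentable $\infty$-categories and left adjoints. The cyclic permutation of three copies of a representation sphere is equivariantly homotopic to the identity. So by \cite[Corollary 2.22]{Rob}, $\Sp_V$ is compactly generated by the objects $S^{-nV}\wedge G/H_+$ with $H\in\lcal_V$. Furthermore, for pointed complexes $X$ and $Y$ with isotropy in $\lcal_V$ and $X$ finite,
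\begin{equation}\label{eq:maps}
[X,Y]=\qq\otimes\colim_n\,[S^{n(V\oplus\rr)}\wedge X,\ S^{n(V\oplus\rr)}\wedge Y]^G.
\end{equation}

For a Lie group, $\Sp_{G,\qq}$ underlies the usual model category of rational orthogonal $G$-spectra \cite[Appendix C]{GM23}. In general it underlies the rationalisation of Fausk's model category \cite{Fau} for the subgroups in $\bigcup_V\lcal_V$, which is the one used in \cite{Bar11}. Indeed, the universal property gives a comparison functor, and the two sides have the same compact generators and the same colimit formula for maps between them.

\begin{lemma}\label{lem:dual}
The compact objects of $\Sp_V$ are dualisable. If $X$ is compact and $K\in\lcal_V$, then $X\wedge D(G/K_+)$ lies in the thick subcategory generated by the $S^{-nV}\wedge G/J_+$ with $J\in\lcal_V$ and $J\subseteq K$.
\end{lemma}
\begin{proof}
The orbit $G/K$ embeds in some $U=V^{\oplus n}$, and the Thom space $T\nu$ of its normal bundle has isotropy in $\lcal_V$. Atiyah duality \cite[III.5.1]{LMS} shows that $S^{-U}\wedge T\nu$ is dual to $G/K_+$. The duality maps and homotopies involve no representation other than $U$, so this holds in $\Sp_V$. The dual $D(G/K_+)$ is a retract of $D(G/K_+)\wedge G/K_+\wedge D(G/K_+)$. Finally, the isotropy groups of $G/K\times G/H$, for $H\in\lcal_V$, lie in $\lcal_V$ and are subconjugate to $K$.
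\end{proof}

For $K\in\lcal_V$, the functor $X\mapsto C_*(X^K;\qq)$ extends uniquely to a symmetric monoidal left adjoint $\Phi^K\colon\Sp_V\to D(\qq)$. Applying $\Phi^K$ and evaluating on the point $eK\in(G/K)^K$ gives a natural map $\map(G/K_+,Y)\to\Phi^KY$.

\begin{lemma}\label{lem:phi}
Let $Y$ be a pointed complex with isotropy in $\lcal_V$, such that $Y^J$ is contractible for all $J\in\lcal_V$ with $J\subsetneq K$. Then $\map(G/K_+,Y)\to\Phi^KY$ is an equivalence.
\end{lemma}
\begin{proof}
Let $U=n(V\oplus\rr)$. The $K$-space $S^U$ is built from $S^{U^K}$ using cells of type $K/J$ with $J\in\lcal_V$ and $J\subsetneq K$. So restriction identifies the space of $K$-maps $S^U\to S^U\wedge Y$ with the space of maps $S^{U^K}\to S^{U^K}\wedge Y^K$. Now use (\ref{eq:maps}).
\end{proof}

\section{Flags of subgroups}\label{sec:flags}

A \textbf{flag of level $V$} is a non-empty chain $\sigma$ in $\lcal_V$; we regard the level as part of the data. Write $t(\sigma)$ for its largest member and $b(\sigma)$ for its smallest. Define
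$$
N_\sigma=\bigcap_{H\in\sigma}N_GH,\qquad W_\sigma=N_\sigma/b(\sigma),\qquad \pi_\sigma=\pi_0W_\sigma,\qquad E_\sigma=V^{b(\sigma)}/V^{t(\sigma)}.
$$
Let $e_\sigma\in H^*(BW_\sigma^e)$ be the Euler class of the complex $W_\sigma$-representation $E_\sigma$, and let
$$R_\sigma=H^*(BW_\sigma^e)[e_\sigma^{-1}].$$
This is a Noetherian graded ring in even degrees, with an action of $\pi_\sigma$. Call $\sigma$ \textbf{essential} if $e_\sigma\neq0$. Equivalently, $E_\sigma^T=0$ for a maximal torus $T$ of $W_\sigma$. We identify a subgroup $K\in\lcal_V$ with the one-term flag $(K)$. Such a flag is essential, and $R_K=H^*(BW_G^eK)$ is a polynomial ring on $d(K)=\rank W_GK$ generators.

There are finitely many conjugacy classes of flags of level $V$. Indeed, their length is at most $\dim V+1$, and conjugation by $b(\sigma)$ preserves $\sigma$. The members of $\lcal_V$ inside $b(\sigma)$ are isotropy groups of a representation of $b(\sigma)$, so they form finitely many $b(\sigma)$-conjugacy classes. The claim follows by induction on the length.

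Let $\sigma$ have level $V$ and let $\tau$ have level $V'\supseteq V$. Suppose that $g\in G$ satisfies
\begin{equation}\label{eq:morphism}
\sigma\subseteq c_V(g\tau g^{-1}),
\end{equation}
where $c_V$ is applied to each member. Conjugation by $g$ induces a homomorphism $W_\tau\to W_\sigma$, and the pullback of $E_\sigma$ is a summand of $E_\tau$. So the image of $e_\sigma$ divides $e_\tau$ and we obtain a ring map $R_\sigma\to R_\tau$. In particular, if $\tau$ is essential then so is $\sigma$.

\begin{definition}
Let $\jcal$ be the category whose objects are the essential flags of all levels. A morphism $\tau\to\sigma$ is an element $g$ as in (\ref{eq:morphism}), taken modulo left multiplication by the preimage of $W_\sigma^e$ in $N_\sigma$. Let $\jcal_V$ be the full subcategory of flags whose level contains $V$, and $\ical_V$ the full subcategory of flags of level $V$.
\end{definition}

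Composition is given by multiplication in $G$, and $R$ is a contravariant functor on $\jcal$. A subgroup of a compact Lie group is not conjugate to a proper subgroup of itself, so $\jcal(\tau,\sigma)$ is either empty or a $\pi_\sigma$-torsor. The functor $c_V\colon\jcal_V\to\ical_V$ is left adjoint to the inclusion, so $\ical_V$ is cofinal in $\jcal_V$.

The next lemma is the reason for asking that $V$ be admissible.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item Let $\tau$ be essential and $H=b(\tau)$. The complexification of $\Lie(W_GH)/\Lie(W_\tau)$ is a summand of the $W_\tau$-representation $E_\tau$, and $W_\tau$ contains a maximal torus of $W_GH$.
\item For any morphism $\tau\to\sigma$ in $\jcal$, the map $W_\tau\to W_\sigma$ takes maximal tori onto maximal tori, and $R_\sigma\to R_\tau$ is flat.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the quotient of $G$ that acts faithfully on the level of $\tau$. For any subgroup $K$ of this quotient, $\mathfrak g^K$ is the Lie algebra of the centraliser of $K$, and it maps onto $\Lie(W_GK)$. The centraliser of $t(\tau)$ lies in $N_\tau$. So $\Lie(W_GH)/\Lie(W_\tau)$ is a quotient of $\mathfrak g^H/\mathfrak g^{t(\tau)}$, whose complexification is a summand of $E_\tau$ by admissibility. A maximal torus $S$ of $W_\tau$ has no non-zero fixed vector in $E_\tau$. It therefore has none in $\Lie(W_GH)/\Lie(W_\tau)$, so it is maximal in $W_GH$.

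For the second part we may assume that $g=1$. Let $H'=b(\sigma)$, which contains $H$. The map $(N_GH\cap N_GH')/H\to W_GH'$ is onto on Lie algebras, since the centraliser of $H'$ normalises both subgroups. By the first part $S$ is a maximal torus of the source. So its image $T$ is a maximal torus of $W_GH'$, and hence of $W_\sigma$. Now $H^*(BW_\tau^e)$ is a module summand of $H^*(BS)$, which is free over $H^*(BT)$, which is free over $H^*(BW_\sigma^e)$. Flatness follows.
\end{proof}

We will use the localisation theorem in the following form. Let $A$ be a compact Lie group and $(Y,Y')$ a finite $A$-CW pair. If $e\in H_A^*(Y)$ restricts to zero on each orbit in $Y\setminus Y'$, then
\begin{equation}\label{eq:localisation}
H_A^*(Y)[e^{-1}]\cong H_A^*(Y')[e^{-1}].
\end{equation}
This holds because $e$ acts nilpotently on $H_A^*(Y,Y')$, by induction over the cells.

\section{The algebraic model}\label{sec:model}

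An \textbf{$R$-module} on a full subcategory of $\jcal$ is a contravariant functor $M$ to graded vector spaces, with compatible $R_\sigma$-module structures on the values $M_\sigma$. Thus $M_\sigma$ is a module over the twisted group ring $R_\sigma[\pi_\sigma]$. We call $M$ \textbf{cartesian} if $R_\tau\otimes_{R_\sigma}M_\sigma\to M_\tau$ is an isomorphism for every morphism $\tau\to\sigma$.

\begin{definition}\label{def:model}
Let $\acal_V$ be the category of cartesian $R$-modules on $\jcal_V$. Let $\acal_V^{\fg}$ be the full subcategory of those $M$ for which each $M_\sigma$ is finitely generated over $R_\sigma$. For $V\subseteq V'$, restriction gives a functor $\acal_V\to\acal_{V'}$. The \textbf{algebraic model for rational $G$-spectra} is
$$\acal(G)=\Ind\big(\colim_V\acal_V^{\fg}\big).$$
\end{definition}

By lemma \ref{lem:flat}, $\acal_V$ and $\acal_V^{\fg}$ are abelian, with kernels and cokernels formed objectwise, and the restriction functors are exact. So $\acal(G)$ is a locally coherent Grothendieck category, and its finitely presented objects form the category $\acal(G)^{\fp}=\colim_V\acal_V^{\fg}$. By cofinality, $\acal_V$ is equivalent to the category of cartesian modules on $\ical_V$. In this description, the functor $\acal_V\to\acal_{V'}$ sends $M$ to the module $\tau\mapsto R_\tau\otimes_{R_{c_V(\tau)}}M_{c_V(\tau)}$.

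We also need a derived version. Consider the $\infty$-category of differential graded $R$-modules on $\jcal_V$, up to objectwise quasi-isomorphism; equivalently, of $R$-modules in functors $\jcal_V^{\op}\to D(\qq)$. Let $\dcal_V$ be the full subcategory of objects with cartesian homology. By flatness and cofinality,
$$\dcal_V=\lim_{\sigma\in\jcal_V^{\op}}D(R_\sigma)=\lim_{\sigma\in\ical_V^{\op}}D(R_\sigma).$$
This is presentably symmetric monoidal under the objectwise derived tensor product. An object is dualisable if and only if each of its values is perfect.

The unit $R$ of $\dcal_V$ is compact. Indeed, $\map(R,N)$ is the homotopy limit of $N$ over $\ical_V^{\op}$. The category $\ical_V$ is essentially finite and its endomorphisms are invertible, so the constant functor $\qq$ has a finite resolution by finitely generated projectives.

For the rest of this section we fix $V$ and work on $\ical_V$. All subgroups named are in $\lcal_V$ unless we say otherwise. An $R_K$-module is \textbf{torsion} if each element is killed by a power of the augmentation ideal.

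\begin{lemma}\label{lem:torsion}
Let $N$ be cartesian, and suppose that $N_K=0$ for all $K\supset H$ with $\dim K/H>0$. Then $N_H$ is torsion.
\end{lemma}
\begin{proof}
Let $T$ be a maximal torus of $W_GH$, and let $\mathfrak p$ be a graded prime of $H^*(BT)$ other than the augmentation ideal. The subspace $\mathfrak p\cap H^2(BT)$ is the annihilator of a non-trivial subtorus $S$. Let $K$ be the result of applying $c_V$ to the preimage of $S$ in $N_GH$. Then $\dim K/H>0$, the torus $T$ normalises $K$, and $V^K=(V^H)^S$.

For $\sigma=(K\supset H)$, the restriction of $e_\sigma$ to $T$ is the product of those weights of $V^H$ that are non-trivial on $S$. So it is not in $\mathfrak p$, and $\sigma$ is essential. Since $R_\sigma\otimes_{R_H}N_H\cong R_\sigma\otimes_{R_K}N_K=0$, the module $H^*(BT)\otimes_{R_H}N_H$ vanishes at $\mathfrak p$. This holds for all such $\mathfrak p$, so this module is torsion, and so is its submodule $N_H$.
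\end{proof}

Now we construct objects from a single subgroup $K$. Let $\ical^K\subseteq\ical_V$ be the full subcategory of flags $\tau$ with $t(\tau)$ conjugate to $K$. For such $\tau$ the maps $\tau\to K$ form a $\pi_K$-torsor. So the left adjoint of evaluation at $K$ sends an $R_K[\pi_K]$-module $M$ to a cartesian module $\widetilde M$ on $\ical^K$, with $\widetilde M_\tau\cong R_\tau\otimes_{R_K}M$. Every cartesian module on $\ical^K$ has this form. Define $f_K(M)$ to be the right Kan extension of $\widetilde M$ to $\ical_V$. For cartesian $N$ we have
\begin{equation}\label{eq:adjunction}
\Hom(N,f_K(M))\cong\Hom_{R_K[\pi_K]}(N_K,M).
\end{equation}

To calculate $f_K(M)_\sigma$, note that any map $\rho\to\sigma$ with $\rho\in\ical^K$ factors through the map $\sigma\cup K'\to\sigma$ given by $g=1$, for some conjugate $K'\supseteq t(\sigma)$ of $K$. The subgroup $K'$ is unique up to conjugation by $W_\sigma^e$. The factorisations form a torsor under $\Gamma(K')=\ker(\pi_{\sigma\cup K'}\to\pi_\sigma)$, which is the automorphism group of $\sigma\cup K'$ over $\sigma$. So these objects span a cofinal subgroupoid of the comma category, and
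\begin{equation}\label{eq:fK}
f_K(M)_\sigma=\prod_{K'}\big(\widetilde M_{\sigma\cup K'}\big)^{\Gamma(K')}.
\end{equation}
The product is over the finitely many $W_\sigma^e$-conjugacy classes of such $K'$ with $\sigma\cup K'$ essential.

The groups $\Gamma(K')$ are finite, so $f_K$ is exact and the same formula calculates the homotopy Kan extension. Hence (\ref{eq:adjunction}) also holds for derived mapping spectra, with $N\in\dcal_V$ and $M$ differential graded. Note that $f_K(M)_K=M$, and that $f_K(M)_J=0$ unless $J$ is subconjugate to $K$.

\begin{proposition}\label{prop:cartesian}
If $M$ is torsion, then $f_K(M)$ is cartesian.
\end{proposition}
\begin{proof}
Fix $\sigma$ and a maximal torus $T$ of $W_\sigma$. For each conjugate $K'\supseteq t(\sigma)$ of $K$ that is normalised by $T$, put
$$M(\sigma,K')=H^*(BT)[e_{\sigma\cup K'}^{-1}]\otimes_{R_{K'}}\widetilde M_{K'}.$$
This is zero if $\sigma\cup K'$ is not essential. We first show that the structure maps $f_K(M)_\sigma\to\widetilde M_{\sigma\cup K'}$ induce an isomorphism
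\begin{equation}\label{eq:basechange}
H^*(BT)\otimes_{H^*(BW_\sigma^e)}f_K(M)_\sigma\ \cong\ \bigoplus_{K'}M(\sigma,K').
\end{equation}

Consider one factor of (\ref{eq:fK}), with $\tau=\sigma\cup K'$. Let $B=W_\sigma^e$ and $A=W_\tau\cap B$, so that $\pi_0A=\Gamma(K')$. The $B$-conjugates of $K'$ that are normalised by $T$ correspond to the points of $(B/A)^T$. This set is finite, since $A$ and $B$ have the same rank by lemma \ref{lem:flat}. We must show that the natural map
$$
H^*(BT)\otimes_{H^*(BB)}Q^{\pi_0A}\longrightarrow\prod_{(B/A)^T}H^*(BT)\otimes_{H^*(BA^e)}Q
$$
is an isomorphism for $Q=\widetilde M_\tau$. Both sides are exact, sum-preserving functors of the $R_\tau[\pi_0A]$-module $Q$, so we may take $Q$ to be free of rank one. The map is then the restriction
$$H_T^*(Y)[e_\tau^{-1}]\longrightarrow H_T^*(Y^T)[e_\tau^{-1}],\qquad Y=B/A^e.$$
Here $e_\tau$ is the Euler class of the bundle $B\times_{A^e}E_\tau$, which contains the complexified tangent bundle of $Y$ by lemma \ref{lem:flat}. If $y\notin Y^T$, then the tangent space to the orbit $Ty$ is non-zero and is fixed by the stabiliser $T_y$. So $e_\tau$ vanishes on that orbit, and (\ref{eq:localisation}) proves (\ref{eq:basechange}).

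It suffices to check the cartesian condition for an inclusion of flags $\sigma'\subseteq\sigma$. We may do so after the faithfully flat extension $R_\sigma\to H^*(BT)[e_\sigma^{-1}]$. The image of $T$ is a maximal torus of $W_{\sigma'}$, so we can apply (\ref{eq:basechange}) to both flags. The source of the map in question becomes the sum of the modules
$$H^*(BT)[e_\sigma^{-1},e_{\sigma'\cup K'}^{-1}]\otimes_{R_{K'}}\widetilde M_{K'},$$
over the conjugates $K'\supseteq t(\sigma')$ of $K$ that are normalised by $T$.

Suppose that $K'\supseteq t(\sigma)$. Then the weights of $E_{\sigma\cup K'}$ are exactly those that occur in $E_\sigma$ or in $E_{\sigma'\cup K'}$. So this summand maps isomorphically to $M(\sigma,K')$.

Suppose instead that $K'\not\supseteq t(\sigma)$. By (\ref{eq:galois}), the subspace $V^{K'}$ of $V^{b(\sigma)}$ has non-zero image in $E_\sigma$. So $E_\sigma$ has a weight $\chi$ that factors through the image $T'$ of $T$ in $W_GK'$. The ring $H^*(BT')$ is finite over $R_{K'}$ and $M$ is torsion, so $\chi$ acts locally nilpotently on this summand. It also acts invertibly, because it divides $e_\sigma$. Hence the summand is zero.
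\end{proof}

For $N\in\dcal_V$, define $\phi^KN=\qq\otimes^{\mathbb L}_{R_K}N_K$. This is the algebraic counterpart of $\Phi^K$.

\begin{lemma}\label{lem:detect}
\begin{enumerate}
\item If $M$ has torsion homology and $J$ is not conjugate to $K$, then $\phi^Jf_K(M)=0$.
\item Let $\mathcal U\subseteq\lcal_V$ be closed under passing to larger subgroups. If $\phi^JN=0$ for all $J\in\mathcal U$, then $N_J=0$ for all $J\in\mathcal U$.
\item If $\phi^JN=0$ for all $J$ not conjugate to $K$, then $N\simeq f_K(N_K)$, and so $\map(R,N)\simeq(N_K)^{h\pi_K}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{eq:fK}), $f_K(M)_J$ is a summand of a finite sum of modules over rings $R_\tau$, with $\tau=(K'\supsetneq J)$. The ring $H^*(BW_\tau^e)$ is finite and flat over $R_J$, and $e_\tau$ has positive degree. So $\qq\otimes^{\mathbb L}_{R_J}R_\tau=0$, which gives the first part.

For the second, suppose that $J\in\mathcal U$ is maximal with $N_J\neq0$. The homology of $N_J$ is torsion by lemma \ref{lem:torsion}. Taking the cofibre of one polynomial generator at a time, we see that $\phi^JN\neq0$.

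For the third, $N$ vanishes at the subgroups strictly containing $K$, by the second part. So $N_K$ has torsion homology and $f_K(N_K)$ lies in $\dcal_V$. The fibre of the unit $N\to f_K(N_K)$ is killed by every $\phi^J$, so it is zero.
\end{proof}

\begin{proposition}\label{prop:injectives}
Every $N\in\acal_V$ has an injective resolution of length at most $\max\{d(K)\mid N_K\neq0\}$. Its terms are finite sums of objects $f_K(I)$, where $I$ is a torsion injective $R_K[\pi_K]$-module.
\end{proposition}
\begin{proof}
The objects $f_K(I)$ lie in $\acal_V$ by proposition \ref{prop:cartesian}, and they are injective by (\ref{eq:adjunction}). For $K$ in a set of representatives of the conjugacy classes, let $I_K$ be the injective hull of the torsion submodule of $N_K$. It is torsion, and it is injective over $R_K$. Extend the inclusion to a map $N_K\to I_K$. These maps give
$$N\longrightarrow I^0=\bigoplus_Kf_K(I_K).$$
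If the kernel were non-zero, we could choose a maximal $K$ at which it is non-zero. It would be torsion there by lemma \ref{lem:torsion}, and so would inject into $I_K$, which is absurd. So $N\to I^0$ is a monomorphism. Let $N^1$ be its cokernel.

The Koszul complex is self-dual, so lemma \ref{lem:detect} shows that $\Ext^*_{R_K}(\qq,f_J(I_J)_K)=0$ for $J$ not conjugate to $K$. Hence $\Ext^i_{R_K}(\qq,I^0_K)$ is zero for $i>0$, and is $\Hom_{R_K}(\qq,N_K)$ for $i=0$. It follows that $\Ext^i_{R_K}(\qq,N^1_K)\cong\Ext^{i+1}_{R_K}(\qq,N_K)$ for all $i\geqslant0$.

Repeating the construction, the $s$-th cokernel satisfies
$$\Hom_{R_K}(\qq,N^s_K)\cong\Ext^s_{R_K}(\qq,N_K).$$
Once $s$ exceeds the stated bound, this is zero for all $K$. Then no $N^s_K$ has non-zero torsion, so $N^s=0$ by lemma \ref{lem:torsion}.
\end{proof}

\section{Formality}\label{sec:formal}

For a flag $\sigma$ of level $V$, let $P_\sigma$ be the space of linear isometries $V^{b(\sigma)}\to\cc^\infty$. It is contractible. The group $W_\sigma$ acts faithfully on $V^{b(\sigma)}$, because $b(\sigma)\in\lcal_V$, so $P_\sigma$ is a universal principal $W_\sigma$-bundle. An element $g$ as in (\ref{eq:morphism}) gives a map $P_\tau\to P_\sigma$, by precomposition with $g^{-1}$, which is equivariant for $W_\tau\to W_\sigma$. So $B_\sigma=P_\sigma/W_\sigma^e$ is a strictly functorial model of $BW_\sigma^e$ on the category $\jcal$. We write $C^*(-)$ for rational cochains, regarded as a commutative algebra in the $\infty$-category $D(\qq)$.

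\begin{theorem}\label{thm:formal}
The functors $\sigma\mapsto C^*(B_\sigma)$ and $\sigma\mapsto H^*(B_\sigma)$, from $\jcal^{\op}$ to commutative algebras in $D(\qq)$, are equivalent. The equivalence induces the identity on cohomology.
\end{theorem}
\begin{proof}
We first reduce to tori. Let $\tcal$ be the category of pairs $(\sigma,T)$, with $\sigma\in\jcal$ and $T$ a maximal torus of $W_\sigma$. A morphism $(\tau,S)\to(\sigma,T)$ is an element $g$ as in (\ref{eq:morphism}) that carries $S$ onto $T$, modulo left multiplication by the preimage of $T$ in $N_\sigma$. Let $q\colon\tcal\to\jcal$ be the forgetful functor.

Fix $(\sigma,T)$, and let $\Omega$ be the Weyl group of $T$ in $W_\sigma^e$. By lemma \ref{lem:flat} and the conjugacy of maximal tori, the lifts of a morphism $\tau\to\sigma$ to a morphism $(\tau,S)\to(\sigma,T)$ form an $\Omega$-torsor. So the object $(\sigma,T)$, with its automorphism group $\Omega$, is cofinal in the comma category $q/\sigma$. The right Kan extension of a contravariant functor $F$ on $\tcal$ is therefore given by $(q_*F)(\sigma)=F(\sigma,T)^{h\Omega}$.

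By Borel's theorem $H^*(B_\sigma)=H^*(P_\sigma/T)^\Omega$. So the natural maps from $C^*(B_\sigma)$ to $q_*C^*(P_\sigma/T)$, and from $H^*(B_\sigma)$ to $q_*H^*(P_\sigma/T)$, are equivalences. It is thus enough to prove the theorem for the functor $(\sigma,T)\mapsto P_\sigma/T$ on $\tcal$.

For this we imitate connections and curvature, using normalised singular cochains. Fix a $\qq$-linear map $\lambda\colon\rr\to\qq$ with $\lambda(1)=1$. Write $P=P_\sigma$, and let $\Lambda$ be the kernel of $\exp\colon\Lie(T)\to T$. Each $\chi\in\Hom(\Lambda,\qq)$ extends to an $\rr$-linear map $\Lie(T)\to\rr$. For a path $u$ in $T$ with a lift $\tilde u$ to $\Lie(T)$, put
$$\langle\chi,u\rangle=\lambda\chi\big(\tilde u(1)-\tilde u(0)\big).$$
Let $\Theta(\sigma,T)$ be the vector space of pairs $(\chi,\theta)$, where $\chi\in\Hom(\Lambda,\qq)$ and $\theta\in C^1(P)$ satisfies
$$\theta(u\cdot\gamma)=\theta(\gamma)+\langle\chi,u\rangle\qquad\text{for all paths $u$ in $T$ and $\gamma$ in $P$}.$$
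The singular $n$-simplices of $T$ act freely on those of $P$, and the quotient is the set of singular $n$-simplices of $P/T$. Also $\langle\chi,-\rangle$ is a homomorphism that vanishes on constant paths. So there is an exact sequence
$$0\longrightarrow C^1(P/T)\longrightarrow\Theta(\sigma,T)\longrightarrow\Hom(\Lambda,\qq)\longrightarrow0.$$

A $2$-simplex of $T$ lifts to $\Lie(T)$, so $\delta\theta$ is invariant under the $2$-simplices of $T$. It therefore descends to a cocycle $\kappa(\theta)\in C^2(P/T)$. The restriction of $\theta$ to a fibre is a cocycle representing $\chi\in H^1(T)$. So $\kappa(\theta)$ represents the transgression of $\chi$, and transgression is an isomorphism since $P$ is contractible.

Place $C^1(P/T)\to\Theta(\sigma,T)$ in cohomological degrees one and two. We have maps of complexes
$$
\Hom(\Lambda,\qq)[-2]\ \xleftarrow{\ \simeq\ }\ \big[\,C^1(P/T)\to\Theta(\sigma,T)\,\big]\ \xrightarrow{(\mathrm{id},\,\kappa)}\ C^*(P/T).
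$$
This construction is natural for homomorphisms of tori and equivariant maps of bundles. Elements of $T$ act trivially on it, as $\langle\chi,u\rangle=0$ for constant $u$. So it is a diagram of strict functors on $\tcal^{\op}$.

We obtain a map $H^2(P/T)[-2]\to C^*(P/T)$ of functors $\tcal^{\op}\to D(\qq)$, inducing the identity on $H^2$. It extends to a map from the free commutative algebra on $H^2(P/T)[-2]$. That algebra is the diagram $H^*(P/T)$, and the extension induces the identity on cohomology.
\end{proof}

\section{The proof}\label{sec:proof}

Let $X\in\scal_V$. For $\sigma\in\jcal_V$, consider the Borel construction
$$X_\sigma=\big(P_\sigma\times X^{t(\sigma)}\big)/W_\sigma^e\longrightarrow B_\sigma.$$
The isotropy groups of $X$ lie in $\lcal_V$, so $X^H=X^{c_{V'}(H)}$ for all subgroups $H$ and all $V'\supseteq V$. Hence an element $g$ as in (\ref{eq:morphism}) carries $X^{t(\tau)}$ into $X^{t(\sigma)}$, and $\sigma\mapsto X_\sigma$ is a functor on $\jcal_V$. Using theorem \ref{thm:formal}, we define a commutative $R$-algebra $C(X)$ by
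$$C(X)_\sigma=R_\sigma\otimes_{H^*(B_\sigma)}C^*(X_\sigma).$$
If we regard $X$ as an object of $\scal_{V'}$ for some $V'\supseteq V$, the result is the restriction of this diagram to $\jcal_{V'}$. So the construction is natural in $V$.

\begin{proposition}\label{prop:functor}
The module $C(X)$ is a dualisable object of $\dcal_V$. The functor $C$ takes finite colimits to limits and finite products to tensor products. There is a natural equivalence of commutative algebras $\phi^KC(X)\simeq C^*(X^K)$.
\end{proposition}
\begin{proof}
The space $B_\sigma$ is simply connected and of finite type, and $X_\sigma\to B_\sigma$ is a fibre bundle whose fibre has finite dimensional cohomology. By the Eilenberg--Moore theorem, for any map $B'\to B_\sigma$ we have
$$C^*(B')\otimes_{C^*(B_\sigma)}C^*(X_\sigma)\simeq C^*(B'\times_{B_\sigma}X_\sigma).$$
Taking $B'=Y_\sigma$ gives the statement about products, and taking $B'$ to be a point gives the statement about $\phi^K$. The statement about colimits is clear. Each $C(X)_\sigma$ is perfect, since $H^*(X_\sigma)$ is finitely generated over the polynomial ring $H^*(B_\sigma)$.

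It remains to show that the homology is cartesian. We may assume that $X$ is an orbit, and that $\tau\to\sigma$ is given by $g=1$. Then $X^{t(\sigma)}=X^H$ for some $H\in\tau$. Taking $B'=B_\tau$ above, we must show that
$$H^*_{W_\tau^e}(X^H)[e_\tau^{-1}]\longrightarrow H^*_{W_\tau^e}(X^{t(\tau)})[e_\tau^{-1}]$$
is an isomorphism. Let $V'$ be the level of $\tau$, and let $x\in X^H\setminus X^{t(\tau)}$. The isotropy group $J$ of $x$ lies in $\lcal_{V'}$, and it contains $b(\tau)$ but not $t(\tau)$. By (\ref{eq:galois}), $(V')^J$ has non-zero image in $E_\tau$. This image is fixed by the stabiliser of $x$ in $W_\tau^e$. So $e_\tau$ vanishes on the orbit of $x$, and (\ref{eq:localisation}) applies.
\end{proof}

Finite coproducts of commutative algebras are tensor products, so $C$ is symmetric monoidal. Therefore $X\mapsto C(X)^\vee$ is a symmetric monoidal functor $\scal_V\to\dcal_V$ that preserves finite colimits. By the Thom isomorphism, its reduced value on $S^V$ is free of rank one at each $\sigma$, and so is invertible. The universal property of $\Sp_V$ gives a symmetric monoidal left adjoint
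$$F\colon\Sp_V\longrightarrow\dcal_V,$$
which is natural in $V$ and satisfies $\phi^KF\simeq\Phi^K$.

The point $eK\in(G/K)^K$ gives a class in $\phi^KF(G/K_+)$. So for $N\in\dcal_V$ there is a map $\map(F(G/K_+),N)\to\phi^KN$, defined just as in section \ref{sec:spectra}.

\begin{lemma}\label{lem:phialg}
If $\phi^JN=0$ for all $J\in\lcal_V$ with $J\subsetneq K$, then $\map(F(G/K_+),N)\to\phi^KN$ is an equivalence.
\end{lemma}
\begin{proof}
The source is $\map(R,C(G/K)\otimes N)$. We have $\phi^JC(G/K)=C^*((G/K)^J)$, which is zero unless $J$ is subconjugate to $K$. So lemma \ref{lem:detect} applies to $C(G/K)\otimes N$, and identifies the source with
$$\big(C(G/K)_K\otimes_{R_K}N_K\big)^{h\pi_K}.$$
Now $(G/K)_K\cong\pi_K\times P_K$, so $C(G/K)_K$ is coinduced from the $R_K$-module $\qq$. Projection to the identity component therefore identifies these fixed points with $\qq\otimes^{\mathbb L}_{R_K}N_K$. This projection is evaluation at $eK$, so it is the given map.
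\end{proof}

\begin{theorem}\label{thm:level}
The functor $F\colon\Sp_V\to\dcal_V$ is an equivalence.
\end{theorem}
\begin{proof}
Call $Y\in\Sp_V$ \emph{good} if $\map(X,Y)\to\map(FX,FY)$ is an equivalence for all compact $X$. Such an $X$ is dualisable by lemma \ref{lem:dual}, so $FX$ is dualisable and hence compact. It follows that the good objects form a localising subcategory, which is closed under smashing with dualisable objects. To show that $F$ is fully faithful, it is enough to show that $G/K_+$ is good for all $K\in\lcal_V$. We use induction over the finite poset of conjugacy classes.

Let $\fcal$ be the set of members of $\lcal_V$ that are conjugate to proper subgroups of $K$. Let $E\fcal$ be the complex with isotropy in $\fcal$ whose $J$-fixed points are contractible for $J\in\fcal$. Let $\widetilde E\fcal$ be the cofibre of $E\fcal_+\to S^0$. By induction $E\fcal_+\wedge G/K_+$ is good, so we need only consider $\widetilde E\fcal\wedge G/K_+$. We have
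$$\map(X,\widetilde E\fcal\wedge G/K_+)\simeq\map(X\wedge D(G/K_+),\widetilde E\fcal),$$
and likewise after applying $F$. By lemma \ref{lem:dual}, it suffices to show that
$$\map(G/J_+,Y)\longrightarrow\map(F(G/J_+),FY)$$
is an equivalence for $Y=S^{nV}\wedge\widetilde E\fcal$ and $J\in\lcal_V$ with $J\subseteq K$. The fixed points of $Y$ are contractible for all members of $\lcal_V$ properly contained in $J$. By lemmas \ref{lem:phi} and \ref{lem:phialg}, the two sides map compatibly, and by equivalences, to $\Phi^JY\simeq\phi^JFY$. So $F$ is fully faithful.

Now let $N\in\dcal_V$ be non-zero. By lemma \ref{lem:detect} there is a minimal $K$ with $\phi^KN\neq0$. Then $\map(F(G/K_+),N)\neq0$ by lemma \ref{lem:phialg}. So the right adjoint of $F$ is conservative, and $F$ is an equivalence.
\end{proof}

\begin{corollary}\label{cor:noetherian}
The category $\acal_V$ is a locally Noetherian Grothendieck category, and $\acal_V=\Ind(\acal_V^{\fg})$.
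\end{corollary}
\begin{proof}
Regard $N\in\acal_V$ as an object of $\dcal_V$ with zero differential. By the theorem it is a filtered colimit of dualisable objects. Taking homology, $N$ is a filtered colimit of objects of $\acal_V^{\fg}$. These are Noetherian, as $\ical_V$ has finitely many isomorphism classes.
\end{proof}

We now pass to derived categories. Let $\bcal$ be a Grothendieck category with a shift automorphism $\Sigma$. A \textbf{differential object} is an object $M$ with a map $M\to\Sigma M$ of square zero. These form a stable combinatorial model category $d\bcal$, in which the cofibrations are the monomorphisms and the weak equivalences are the homology isomorphisms; see \cite{BR}, or the argument of \cite[Proposition 3.13]{Bek}. We write $D(\bcal)$ for its underlying $\infty$-category. If $I$ is an injective object with zero differential, then taking homology gives
\begin{equation}\label{eq:injective}
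[N,I]\cong\Hom_\bcal(H_*N,I).
\end{equation}

\begin{proposition}\label{prop:derived}
The evident functor $D(\acal_V)\to\dcal_V$ is an equivalence, natural in $V$.
\end{proposition}
\begin{proof}
Let $I$ be a torsion injective $R_K[\pi_K]$-module. The formula (\ref{eq:injective}) holds for $f_K(I)$ in $D(\acal_V)$. It also holds in $\dcal_V$, by the derived form of (\ref{eq:adjunction}). So the functor is bijective on maps into the objects $f_K(I)$.

Take an object $N$ of either category. By (\ref{eq:injective}), the embedding $H_*N\to I^0$ of proposition \ref{prop:injectives} is induced by a map $N\to I^0$. Its cofibre has homology $I^0/H_*N$. Repeating this, we reach zero after finitely many steps. So each category is the thick subcategory generated by the objects $f_K(I)$, and the result follows.
\end{proof}

Taking the colimit over $V$ of theorem \ref{thm:level} and proposition \ref{prop:derived} proves part 1 of theorem \ref{thm:main}. For any $G$, taking homology on compact objects and extending by filtered colimits gives a homology theory
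$$\pi_*^\acal\colon\Sp_{G,\qq}\longrightarrow\acal(G).$$

For part 2 we recall two facts about a locally coherent category $\bcal$ and a finitely presented object $M$, see \cite[Section 15.3]{KS}. The functors $\Ext^s_\bcal(M,-)$ commute with filtered colimits, and on finitely presented objects they agree with Yoneda $\Ext$ in $\bcal^{\fp}$. Yoneda $\Ext$ commutes with filtered colimits of abelian categories along exact functors. So for finitely presented $M$ and $N$,
\begin{equation}\label{eq:ext}
\Ext^s_{\acal(G)}(M,N)=\colim_V\Ext^s_{\acal_V}(M,N).
\end{equation}
By proposition \ref{prop:injectives}, this vanishes for $s>\rank G$.

\begin{lemma}\label{lem:compact}
Let $\bcal$ be locally coherent, with a shift. Suppose that there is an $r$ such that $\Ext^s$ vanishes between finitely presented objects for $s>r$. Then $D(\bcal)$ is compactly generated by the finitely presented objects with zero differential, and for two such objects
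$$[M,N]\cong\bigoplus_{s\geqslant0}\Ext^s_\bcal(M,\Sigma^{-s}N).$$
\end{lemma}
\begin{proof}
First consider the ordinary derived category of unbounded complexes in $\bcal$. Let $M$ be finitely presented. The functor $\Hom(M,-)$ has cohomological dimension at most $r$, so its derived functor can be calculated on any complex of acyclic objects \cite[Tag 07K7]{Stacks}. Sums of acyclic objects are acyclic, so $M$ is compact. These objects generate, since non-zero homology is detected by a map from a finitely presented object to the cycles.

A differential object $N$ unfolds to a complex $UN=(\cdots\to N\to\Sigma N\to\Sigma^2N\to\cdots)$. The functor $U$ has a left adjoint $C\mapsto\bigoplus_s\Sigma^{-s}C^s$. Both functors preserve sums and homology isomorphisms, and $U$ detects homology isomorphisms. So the derived left adjoint takes compact generators to compact generators. If $N$ has zero differential, then $UN=\bigoplus_s(\Sigma^sN)[-s]$, and the formula follows by adjunction.
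\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}, part 2]
Suppose that $G$ has finite rank. Lemma \ref{lem:compact} applies to $\acal(G)$ and to each $\acal_V$. The exact functors $\acal_V\to\acal(G)$ induce a left adjoint $\colim_VD(\acal_V)\to D(\acal(G))$. It takes a set of compact generators onto a set of compact generators, and it is fully faithful on them by (\ref{eq:ext}). So it is an equivalence.

The model category of rational $G$-spectra is Quillen equivalent to a combinatorial one by \cite[Theorem 3.3.3]{SS03}. An equivalence between the $\infty$-categories underlying two combinatorial model categories comes from a zig-zag of Quillen equivalences \cite[Remark A.3.7.7]{Lur}.
\end{proof}

\section{The Adams spectral sequence}\label{sec:adams}

In this section $G$ is second countable and has finite rank $r$. Then there is a countable cofinal set of representations $V$. So $\acal(G)^{\fp}$ has countably many isomorphism classes of objects and countable sets of maps.

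\begin{lemma}\label{lem:baer}
Let $\bcal$ be locally coherent, and suppose that $\Ext^s$ vanishes between finitely presented objects for $s>m$. If $\bcal^{\fp}$ is essentially countable, then $\bcal$ has injective dimension at most $m+1$. If every finitely presented object is Noetherian, then it has injective dimension at most $m$.
\end{lemma}
\begin{proof}
By Baer's criterion, it is enough to consider $\Ext^s(P/Q,-)$ for $P$ finitely presented and $Q\subseteq P$. In the Noetherian case $P/Q$ is finitely presented. In the countable case it is a sequential colimit of finitely presented objects $M_i$, and there is an exact sequence $0\to\bigoplus M_i\to\bigoplus M_i\to P/Q\to0$.
\end{proof}

So the injective dimension of $\acal(G)$ is at most $r+1$. The next lemma provides lower bounds.

\begin{lemma}\label{lem:lower}
Let $M\in\acal_V^{\fg}$, and suppose that $M_K$ is non-zero and finite dimensional for some $K\in\lcal_V$. Then $\Ext^{d(K)}_{\acal(G)}(M,N)\neq0$ for some finitely presented $N$.
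\end{lemma}
\begin{proof}
Let $d=d(K)$. The module $M_K$ has projective dimension $d$ over $R_K$, so $\Ext^d_{R_K}(M_K,\Sigma^t\qq)\neq0$ for some $t$. Let $L$ be the $R_K[\pi_K]$-module coinduced from $\Sigma^t\qq$. Applying $f_K$ to a torsion injective resolution of $L$, we see that evaluation at $K$ gives an isomorphism
$$\Ext^d_{\acal_V}(M,f_K(L))\cong\Ext^d_{R_K[\pi_K]}(M_K,L)\neq0.$$
A non-zero class comes from a finitely generated subobject $N$ of $f_K(L)$. It is detected by evaluation at $K$. This exact functor is defined compatibly at all levels $V'\supseteq V$, so the class is non-zero in the colimit (\ref{eq:ext}).
\end{proof}

For $K=\ker V$, the object $k_V=f_K(\qq)$ is $\qq$ at $K$ and is zero at all other flags of level $V$. For large $V$ we have $d(K)=r$. So the injective dimension of $\acal(G)$ is at least $r$.

\begin{proposition}\label{prop:lie}
If $G$ is a compact Lie group, then $\acal(G)$ has injective dimension $r$.
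\end{proposition}
\begin{proof}
Let $T$ be a maximal torus of $G$ and let $Z$ be its centraliser, so that $Z^e=T$. We need only use faithful representations $V$ with $Z\in\lcal_V$. Call a subgroup \emph{small} if it is subconjugate to $Z$. A subgroup $H$ is small if and only if $c_V(H)$ is small.

Let $\sigma$ be an essential flag with $H=b(\sigma)\subseteq Z$. The image of $T$ is a maximal torus of $W_GH$. By lemma \ref{lem:flat} we may assume, after conjugating $\sigma$ by an element of $N_GH$, that this image lies in $W_\sigma$. Then $E_\sigma^T=0$, so $V^Z\subseteq(V^H)^T\subseteq V^{t(\sigma)}$. By (\ref{eq:galois}) we have $t(\sigma)\subseteq Z$. So either all the members of an essential flag are small or none are. It follows that $\acal(G)=\acal'\times\acal''$, where $\acal'$ is the part over the small subgroups.

If $d(H)=r$, then $H$ is finite and is normalised, hence centralised, by a maximal torus of $G$. So $d(H)\leqslant r-1$ whenever $H$ is not small. Proposition \ref{prop:injectives}, (\ref{eq:ext}) and lemma \ref{lem:baer} show that $\acal''$ has injective dimension at most $r$. It remains to prove that every finitely presented object of $\acal'$ is Noetherian.

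A finitely presented object $P$ has a value $P_H$ at every subgroup $H$, namely its value at the flag $(H)$ at any large enough level. We claim that, for $P$ in $\acal'$, the module $P_H$ has non-zero torsion for only finitely many conjugacy classes of $H$. Suppose that $P$ is defined at level $V$, let $H$ be small and put $K=c_V(H)$. Then $P_H=R_H\otimes_{R_K}P_K$. The map $\Lie(W_GH)\to\Lie(W_GK)$ is onto, as in the proof of lemma \ref{lem:flat}, so it is the projection onto a direct factor. Hence $R_H$ is a polynomial ring over $R_K$ on $d(H)-d(K)$ generators. For small subgroups $d(H)=r-\dim H$. So $P_H$ can have non-zero torsion only if $K^e\subseteq H\subseteq K$. The claim follows, as $\lcal_V$ has finitely many conjugacy classes.

Now let $Q_1\subseteq Q_2\subseteq\cdots$ be a chain of finitely presented subobjects of $P$, and suppose that it is not eventually constant. Let $n(i)$ be the largest dimension of a subgroup $H$ with $(Q_j/Q_i)_H\neq0$ for some $j>i$. If $H$ attains this maximum, then $(Q_j/Q_i)_H$ is torsion by lemma \ref{lem:torsion}. It is a submodule of $(P/Q_i)_H$. By the claim applied to $P/Q_i$, only finitely many conjugacy classes attain the maximum. At each of them the chain $(Q_j)_H$ stabilises, because $P_H$ is Noetherian. So $n(i')<n(i)$ for large $i'$. This cannot continue indefinitely, so $P$ is Noetherian.
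\end{proof}

\begin{proposition}\label{prop:nonlie}
If $G$ is not a Lie group, then $\acal(G)$ has injective dimension $r+1$.
\end{proposition}
\begin{proof}
The Lie quotients of $G$ have bounded rank, and hence bounded dimension. So we can choose $V_0\subseteq V_1\subseteq\cdots$ with kernels $K_0\supsetneq K_1\supsetneq\cdots$ such that each $G/K_i$ has rank $r$ and each $K_i/K_{i+1}$ is finite. Let $k_i=k_{V_i}$.

Consider $k_i$ at level $V_{i+1}$. Its value at $\tau$ is zero unless $t(\tau)\subseteq K_i$, in which case it is $R_\tau\otimes_{R_{K_i}}\qq$. The finite normal subgroup $K_i/K_{i+1}$ is centralised by the identity component of $G/K_{i+1}$. So for such $\tau$ we have $H^*(BW_\tau^e)=R_{K_i}$, and the value is $\qq$ if $\tau$ has one member and zero otherwise. Hence $k_i\cong k_{i+1}\oplus c_i$, where $(c_i)_{K_i}=\qq$.

By lemma \ref{lem:lower} there are finitely presented objects $N_i$ with $\Ext^r(c_i,N_i)\neq0$. Let $N=\bigoplus N_i$, and let $k$ be the colimit of the projections $k_i\to k_{i+1}$. The Milnor sequence gives an injection
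$$\lim{}^1\Ext^r(k_i,N)\longrightarrow\Ext^{r+1}(k,N).$$
The groups $A_i=\Ext^r(k_i,N)$ are countable and form a strictly decreasing chain. So $\lim^1A_i$, which is the cokernel of $A_0\to\lim A_0/A_i$, is uncountable.
\end{proof}

This completes the proof of theorem \ref{thm:main}.

\begin{corollary}\label{cor:adams}
Let $G$ be second countable and of finite rank $r$. For any rational $G$-spectra $X$ and $Y$, there is a strongly convergent spectral sequence
$$E_2^{s,t}=\Ext^{s,t}_{\acal(G)}\big(\pi_*^\acal X,\pi_*^\acal Y\big)\Longrightarrow[X,Y]^G_{t-s}.$$
Its $E_2$-term vanishes for $s>r+1$, and for $s>r$ if $G$ is a Lie group.
\end{corollary}
\begin{proof}
Work in $D(\acal(G))$. Use (\ref{eq:injective}) to realise a finite injective resolution of $\pi_*^\acal Y$ by a finite tower, and apply $[X,-]_*$.
\end{proof}

\section{Relation to profinite groups, the circle and the infinite torus}\label{sec:relations}

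Suppose that $G$ is profinite. Then only the one-term flags are essential, so $\acal_V$ is the product, over the conjugacy classes in $\lcal_V$, of the categories of graded $\qq[W_GH]$-modules. For $G=\zz_p$ and $V$ the regular representation of $\zz/p^n$, an object of $\acal_V$ is a list of $\qq[\zz/p^k]$-modules for $0\leqslant k\leqslant n$. Increasing $n$ repeats the last module, which is the algebraic inflation functor of \cite{Bar11}.

For any profinite $G$ the categories $\acal_V$ are semisimple, so $\pi_*^\acal$ identifies the homotopy category of compact rational $G$-spectra with $\acal(G)^{\fp}$. Hence $\acal(G)$ is the category of graded rational Mackey functors. If $G$ is infinite and second countable, it has injective dimension one, and corollary \ref{cor:adams} becomes a short exact sequence
$$0\to\Ext^1_{\acal(G)}\big(\pi_*^\acal\Sigma X,\pi_*^\acal Y\big)\to[X,Y]^G\to\Hom_{\acal(G)}\big(\pi_*^\acal X,\pi_*^\acal Y\big)\to0.$$
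This does not agree with the formula in terms of Cantor--Bendixson rank stated in \cite{BS}, which would give dimension two for $\zz_p\times\zz_q$ with $p\neq q$. The value one can be confirmed independently. The Mackey functors are modules over a countable von Neumann regular ring with local units, and such a ring is hereditary.

Next let $G$ be the circle, with standard character $z$, and let $V=\cc\oplus\bigoplus_{n\mid m}z^n$. Then $\lcal_V$ consists of $G$ and the cyclic groups $C_n$ with $n\mid m$. We have $R_G=\qq$ and $R_{C_n}=\qq[c]$, and every longer flag has ring $\qq[c,c^{-1}]$. An object of $\acal_V$ amounts to a graded vector space $M_G$ and $\qq[c]$-modules $M_n$, with isomorphisms
$$M_n[c^{-1}]\cong\qq[c,c^{-1}]\otimes M_G.$$
So a finitely presented object of $\acal(G)$ is given by finitely generated data of this kind for all $n$, with $M_n=\qq[c]\otimes M_G$ for almost all $n$. This is the shape of the standard model of \cite{Gre99}.

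Finally, we explain why groups of infinite rank need the formulation in part 1 of theorem \ref{thm:main}.

\begin{proposition}
Let $G$ be a countably infinite product of circles. There is a non-zero rational $G$-spectrum $X$ with $\pi_*^\acal X=0$. So $\pi_*^\acal$ does not lift to an equivalence between $\Sp_{G,\qq}$ and $D(\acal(G))$.
\end{proposition}
\begin{proof}
Let $t_i\colon S^1\to S^0$ be inflated from the transfer of the $i$-th circle. Let $X$ be the colimit of
$$S^0\xrightarrow{\ t_1\ }S^{-1}\xrightarrow{\ t_2\ }S^{-2}\longrightarrow\cdots.$$
The object $\pi_*^\acal S^0=R$ lies in even degrees. So each $t_i$ induces zero, and $\pi_*^\acal X=0$.

The product $t_1\cdots t_n$ is inflated from the transfer of the $n$-torus $T^n$. This transfer generates the summand $H_0(BT^n)$ in the tom Dieck splitting of $\pi_n^{T^n}(S^0)\otimes\qq$. Inflation to a larger torus is injective, being split by geometric fixed points. So $t_1\cdots t_n$ is non-zero for every $n$. Since $S^0$ is compact, the map $S^0\to X$ is non-zero.
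\end{proof}

\end{document}
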